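\documentclass[10pt,letterpaper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[A dichotomy for mapping tori of right-angled Artin groups]{A dichotomy for Dehn functions of mapping tori\\ of right-angled Artin groups}
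\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping torus of any automorphism of any right-angled Artin group has a Dehn function that is either polynomially bounded or exponential. It is exponential exactly when some representative of a power of the automorphism grows exponentially on each of two commuting invariant parabolic subgroups. We also determine the Dehn functions of all mapping tori of the right-angled Artin group of the four-vertex path. Infinitely many occur, among them $n^{7/2}$, $(n\log n/\log\log n)^2$, and $n^2\exp(\kappa\sqrt{\log n})$ for a dense set of $\kappa>0$.

\smallskip
\noindent\emph{Mathematics Subject Classification:} 20F65, 20F36, 20E36.\\
\emph{Key words and phrases:} Dehn function, right-angled Artin group, mapping torus, median, distortion.
\end{abstract}

\maketitle

\section{Our results}

How much of the dynamics of an automorphism is visible in the geometry of its mapping torus? For a finitely presented group $G$ and $\Phi\in\Aut(G)$, let
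$$M_\Phi \ = \ G\rtimes\langle t\rangle, \qquad t^{-1}gt=\Phi(g).$$
We measure the geometry of $M_\Phi$ by its Dehn function $\delta_\Phi$. As usual, $f\preceq g$ means that $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ means that $f\preceq g\preceq f$. Our groups $G$ are the right-angled Artin groups (RAAGs). The RAAG $A=A_\Gamma$ is generated by the vertices of a finite graph $\Gamma$, subject to adjacent vertices commuting.

The two extreme cases are classical.

\begin{theorem*}[Bridson--Gersten \cite{BGe}, Bridson--Pittet \cite{BP}]
If $\Phi\in\GL(k,\Z)$ has an eigenvalue off the unit circle, then $\delta_\Phi(n)\simeq 2^n$. If not, then $\delta_\Phi(n)\simeq n^{c+1}$, where $c$ is the maximal size of a Jordan block of $\Phi$.
\end{theorem*}

\begin{theorem*}[Bridson--Groves \cite{BGr}]
Every $\Phi\in\Aut(F_k)$ has $\delta_\Phi(n)\preceq n^2$.
\end{theorem*}

So exponential growth of $\Phi$ forces an exponential Dehn function at one extreme and never does so at the other. Following a suggestion of Vogtmann, Pueschel and Riley \cite{PR} took up the problem of what happens in between. They computed $\delta_\Phi$ for the three-generator RAAGs and for $F_k\times F_l$ with $k,l\ge2$, and always found an integer power of $n$ or an exponential. They left the general case open and proposed the four-vertex path as a next example. To our knowledge, the only upper bound available for an exponentially growing automorphism of a general RAAG has been $2^n$.

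We determine, for every RAAG, which mapping tori have exponential Dehn function, and we show that all the others satisfy a polynomial isoperimetric inequality. A subgroup of $A_\Gamma$ is \emph{parabolic} if it is conjugate to the subgroup $A_\Delta$ generated by some set $\Delta$ of vertices. Growth of automorphisms is defined in Section~\ref{s:growth}.

\begin{definition*}
An automorphism $\Phi$ of a RAAG has an \emph{exponential pair} if there are parabolic subgroups $P$ and $Q$ with $[P,Q]=1$, and an automorphism $\Psi$ in the outer class of a positive power of $\Phi$, such that $\Psi$ restricts to exponentially growing automorphisms of both $P$ and $Q$. We allow $P=Q$, in which case $P$ is abelian.
\end{definition*}

\begin{theorem}\label{t:main}
Suppose $A$ is any RAAG and $\Phi\in\Aut(A)$. Exactly one of the following holds.
\begin{enumerate}
\item $\Phi$ has an exponential pair, and $\delta_\Phi(n)\simeq 2^n$.
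\item $\Phi$ has no exponential pair, and $\delta_\Phi$ is bounded above by a polynomial.
\end{enumerate}
\end{theorem}

In particular, having an exponential pair is a quasi-isometry invariant among these mapping tori. For many graphs the first case cannot occur, however fast $\Phi$ grows.

\begin{corollary}\label{c:main}
If $\Gamma$ has no induced $4$-cycle and no two vertices with the same star, then every mapping torus of $A_\Gamma$ has polynomially bounded Dehn function. This applies to every tree with at least three vertices.
\end{corollary}

The known examples suggest that ``bounded above by a polynomial'' might be improved to ``equivalent to a polynomial.'' It cannot, and the four-vertex path already shows this.

\begin{theorem}\label{t:path}
Let $A=\langle a,b,c,d\mid [a,b],[b,c],[c,d]\rangle$. Every $\Psi\in\Aut(A)$ has a positive power that agrees in $\Out(A)$ with
$$\Phi:\quad a\mapsto ab^pc^k,\quad b\mapsto b,\quad c\mapsto c,\quad d\mapsto dc^qb^l$$
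for some $p,q,k,l\in\Z$. The Dehn function $\delta=\delta_\Psi\simeq\delta_\Phi$ is as follows.
\begin{enumerate}
\item Suppose $pq=0$. Then $\delta(n)\simeq n^3$ if $p\ne0=k$ or $q\neq0=l$, and $\delta(n)\simeq n^2$ otherwise.
\item Suppose $pq\ne0$ and $kl=0$. Then $\delta(n)\simeq n^4$ if $k=l=0$, and $\delta(n)\simeq n^{7/2}$ otherwise.
\item Suppose $pqkl\neq0$, and let $\rho=pq/(kl)$. Then
$$\delta(n)\ \simeq\ \begin{cases} n^2 & \text{if } -1<\rho\le1,\\[2pt] \left(n\log n/\log\log n\right)^2 & \text{if }\rho=-1,\\[2pt] n^2\exp\big(2\sqrt{\log|\rho|\,\log n}\,\big)&\text{if }|\rho|>1.\end{cases}$$
\end{enumerate}
\end{theorem}

Logarithms are natural. Different values of $|\rho|>1$ give inequivalent functions, so the mapping tori of this one four-generator RAAG have infinitely many Dehn functions. Non-integer exponents were first made plentiful by Brady and Bridson \cite{BB}, and Dehn functions just above $n^2$ were constructed by Olshanskii and Sapir \cite{OS}. Here such functions come from automorphisms of linear growth.

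We do not determine the exact Dehn function in case (2) of Theorem~\ref{t:main} for general $\Gamma$, and the degrees our proof gives are far from sharp. In view of Theorem~\ref{t:path}, it would be interesting to know whether irrational exponents occur.

\section{Overview}

Section~\ref{s:prelim} contains background and the exponential lower bound, which is the easy half of Theorem~\ref{t:main}. Section~\ref{s:median} develops our main tool. We prove the polynomial upper bound in Sections~\ref{s:products} and~\ref{s:irred}, and Theorem~\ref{t:path} in Section~\ref{s:path}.

The upper bound goes by induction on the number of vertices of $\Gamma$. Direct products yield to the methods of \cite{PR}, and free products to the relative hyperbolicity theorem of Dahmani and Li \cite{DL}. The substance lies in the case where $\Gamma$ is connected and is not a join. There we turn a loop of length $n$ in $M_\Phi$ into a polygon in $A$ whose sides lie in cosets of smaller invariant RAAGs. We then use medians to cut it into polynomially many polygons, each inside one such coset. The new vertices may be exponentially far from the identity in $A$. We need them to be only polynomially far in $M_\Phi$.

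This would follow if $\Phi$ coarsely preserved medians. Fioravanti \cite{F1} showed that it does so precisely when it is untwisted. For twisted $\Phi$, we build a sequence of sheared medians on $A$, one for each level of the mapping torus, so that consecutive medians almost agree. The absence of exponential pairs lets us keep the shears of polynomial size.

For Theorem~\ref{t:path}, we show that the Dehn function is the product of the distortion functions of $\langle b\rangle$ and $\langle c\rangle$. A short word for a power of $c$ helps to make a shorter word for a power of $b$, and vice versa. The unusual functions solve the resulting recursion.

\section{Preliminaries}\label{s:prelim}

We write $\poly(n)$ for a quantity bounded by $C(1+|n|)^C$. Here and elsewhere $C$ depends only on the group, the automorphism and other fixed choices, and may change from line to line. We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants. The \emph{cost} of converting a word $w$ to a word $w'$ is $\Area(w^{-1}w')$. All cosets are left cosets.

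\subsection{Dehn functions and growth}\label{s:growth}
Composing $\Phi$ with an inner automorphism does not change $M_\Phi$, and replacing $\Phi$ by a positive power replaces $M_\Phi$ by a finite index subgroup. Neither changes $\delta_\Phi$ up to $\simeq$. RAAGs have at most quadratic Dehn functions, and their mapping tori have $\delta_\Phi(n)\preceq2^n$. See \cite[Section 3]{PR} for these facts and for corridors in van Kampen diagrams.

Let $G$ have finite generating set $X$, and put $g_\Phi(n)=\max_{x\in X}|\Phi^n(x)|$ for $n\in\Z$. We say that $\Phi$ \emph{grows polynomially} if $g_\Phi(n)\le\poly(n)$ for all $n\in\Z$. It \emph{grows exponentially} if there is $\lambda>1$ with $g_\Phi(n)\ge\lambda^{|n|}$ for all $n\in\Z$. Since $g_\Phi$ is submultiplicative, the latter holds if and only if both limits $\lim_{n\to\infty}g_\Phi(\pm n)^{1/n}$ exceed $1$. So both properties are unaffected by changing $X$ or passing to a power. They depend only on the outer class: following $\Phi$ by conjugation by $h$ changes $\Phi^n$ by conjugation by a product of $|n|$ elements $\Phi^i(h)^{\pm1}$, with $i$ between $0$ and $n$.

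An element of $\GL(k,\Z)$ with an eigenvalue off the unit circle has eigenvalues on both sides of the circle, so grows exponentially. Any other element has a unipotent power, by Kronecker's theorem, and grows polynomially.

\subsection{Automorphisms of RAAGs}
Let $V$ be the vertex set of $\Gamma$. We identify subsets of $V$ with the subgraphs they induce. The link $\lk(v)$ is the set of neighbors of $v$, and the star is $\st(v)=\lk(v)\cup\{v\}$. Write $u\le v$ if $\lk(u)\subseteq\st(v)$; this is a preorder. Let $\Aut^0(A)$ be the group generated by
\begin{itemize}
\item the \emph{inversions} $u\mapsto u^{-1}$,
\item the \emph{transvections} $u\mapsto uv$, for distinct $u\le v$, and
\item the \emph{partial conjugations}, which conjugate one component of $\Gamma-\st(x)$ by the vertex $x$.
\end{itemize}
It contains the inner automorphisms. Together with the graph symmetries, which normalize it, it generates $\Aut(A)$ \cite{L,S}. So it has finite index.

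Write $g\mapsto\bar g$ for the abelianization $A\to\Z^V$ and $\Phi_{ab}$ for the induced map. For $\Phi\in\Aut^0(A)$, the vector $\Phi_{ab}(\bar u)$ lies in the span of $\{\bar v\mid v\ge u\}$.

Let $\Delta^\perp$ be the set of vertices outside $\Delta$ adjacent to all of $\Delta$. The normalizer of $A_\Delta$ is $A_{\Delta\cup\Delta^\perp}$ \cite{CCV}. A \emph{join} is a disjoint union of two nonempty sets $J_1,J_2$ with $J_2\subseteq J_1^\perp$. Put
$$D(v)=\{u\mid\st(u)\subseteq\st(v)\},\qquad U(v)=\{w\mid\st(v)\subseteq\st(w)\},\qquad [v]=D(v)\cap U(v).$$
Call $v$ \emph{dominant} if $D(v)\ne\{v\}$. These are the twist-dominant vertices of \cite{BCV}. If $u$ and $u'$ are equal or adjacent, then $U(u)\cup U(u')$ is a clique. Indeed, for $v\in U(u)$ and $w\in U(u')$ we have $u'\in\st(v)$, so $v\in\st(u')\subseteq\st(w)$.

Call $\Delta\subseteq V$ \emph{stable} if
\begin{enumerate}
\item[(i)] $u\in\Delta$ and $u\le w$ imply $w\in\Delta$, and
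\item[(ii)] for each $x\notin\Delta$, the set $\Delta$ meets at most one component of $\Gamma-\st(x)$.
\end{enumerate}
This is the invariance criterion of Day and Wade \cite{DW}. The next lemma is in the spirit of \cite{CCV,DW}.

\begin{lemma}\label{l:stable}
\begin{enumerate}
\item If $\Lambda\subseteq\Delta$ are stable and $\Phi\in\Aut^0(A)$, then some automorphism in the outer class of $\Phi$ preserves both $A_\Lambda$ and $A_\Delta$.
\item The following are stable: intersections of stable sets; $\Delta\cup\Delta^\perp$ for nonempty stable $\Delta$; components of $\Gamma$ with at least two vertices; maximal joins.
\item If $v$ is not dominant, then $\lk(v)$ is stable. If $v$ is dominant, then $\st(v)$ and $U(v)$ are stable, and $\st(v)-D(v)$ satisfies \textup{(i)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to check the generators. Inversions and transvections preserve both subgroups by (i). Consider a partial conjugation by $x$. It preserves $A_\Delta$ if $x\in\Delta$, and by (ii) it otherwise acts on $A_\Delta$ trivially or as conjugation by $x$. The same goes for $\Lambda$. So either it or its composite with conjugation by $x^{-1}$ preserves both.

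(2) Intersections and components are immediate. If $u\in\Delta^\perp$ and $u\le w$, then $\Delta\subseteq\st(w)$, so $w\in\Delta\cup\Delta^\perp$. If $x\notin\Delta\cup\Delta^\perp$, then $\Delta-\st(x)$ is nonempty, lies in one component of $\Gamma-\st(x)$, and is adjacent to all of $\Delta^\perp$. So $\Delta\cup\Delta^\perp$ is stable.

Let $J=J_1\sqcup J_2$ be a maximal join and $x\notin J$. By maximality, $\st(x)$ contains neither $J_1$ nor $J_2$. So no $u\in J$ has $u\le x$, and $J-\st(x)$ is connected.

(3) Both $\lk(v)$ and $\st(v)$ satisfy (ii), since for $x\notin\st(v)$ the set $\st(v)-\st(x)$ is connected through $v$. Cliques also satisfy (ii). Suppose $u\in\lk(v)$ and $u\le w$. Then $v\in\st(w)$, so $w\in\st(v)$, and $w=v$ is possible only if $u\in D(v)$. This proves the first claim.

Now let $u_0\in D(v)-\{v\}$ and $v\le w$. Then $u_0\in\st(w)$, so $w\in\st(u_0)\subseteq\st(v)$, and hence $w\in U(v)$. Thus $U(v)=\{w\mid w\ge v\}$, and both $U(v)$ and $\st(v)$ satisfy (i). Finally, if $u\in\st(v)$ and $u\le w\in D(v)$, then $u\le v$ and so $u\in D(v)$.
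\end{proof}

\subsection{Medians}\label{s:medians}
We recall standard facts about cube complexes and median algebras; see \cite{R}. The Cayley graph of $A$ is the $1$-skeleton of a CAT(0) cube complex, and $d(x,y)=|x^{-1}y|$ is the number of hyperplanes separating $x$ from $y$. Each hyperplane has a label $v\in V$, and its dual edges are the edges $(g,gv)$ with $g$ in some coset of $A_{\lk(v)}$. Hyperplanes that cross have adjacent labels. Two elements lie in the same coset of $A_\Delta$ exactly when all hyperplanes separating them have labels in $\Delta$. These cosets are convex. The nearest point projection $\pi:A\to A_\Delta$ is $1$-Lipschitz, and $\pi(x)$ lies on a geodesic from $x$ to any given point of $A_\Delta$.

The \emph{median} $m(x,y,z)$ is the element that lies, for every hyperplane, on the side containing at least two of $x,y,z$. It is $1$-Lipschitz in each variable. A \emph{square} consists of four distinct points $x_i$, $i\in\Z/4$, with $m(x_{i-1},x_i,x_{i+1})=x_i$. We will use three properties.
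\begin{enumerate}
\item[(M1)] If $z,z'$ lie in one coset of $A_\Delta$, then so do $m(x,y,z)$ and $m(x,y,z')$.
\item[(M2)] If a coset of $A_\Delta$ contains $x$ and $y$, then it contains $m(x,y,z)$.
\item[(M3)] Every square lies in a coset of $A_J$ for some maximal join $J$.
\end{enumerate}
For (M1), a hyperplane separating the two medians separates $z$ from $z'$. Property (M2) is convexity. For (M3), a hyperplane separating points of a square cuts it into two opposite sides. There are two ways to do this, and hyperplanes of one kind cross those of the other, so their labels form a join.

Finitely generated free median algebras are finite. A finite median algebra is the vertex set of a CAT(0) cube complex that induces its median.

\subsection{The exponential lower bound}
The following argument is the corridor argument of \cite{BGe} and \cite[Section 7]{PR}.

\begin{lemma}\label{l:lower}
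If $\Phi$ has an exponential pair, then $\delta_\Phi(n)\simeq2^n$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ itself preserves $P$ and $Q$. Parabolic subgroups are undistorted. So there are $\lambda>1$ and $\epsilon>0$ such that, for each $n\geq 1$, some generator $x$ of $P$ and some generator $y$ of $Q$ satisfy $|\Phi^{-n}(x)|,|\Phi^n(y)|\ge\epsilon\lambda^n$ in $A$. Since $[P,Q]=1$, the word
$$x^{-1}\,t^{-2n}y^{-1}t^{2n}\,x\,t^{-2n}y\,t^{2n}$$
represents the identity. Its length is $O(n)$. Take any van Kampen diagram for it, and measure height by the exponent sum of $t$. Exactly four boundary edges join heights $-n$ and $-n+1$. The $t$-corridors pair these edges without crossing, so the second is paired with the first or the third. One side of that corridor represents $t^{-n}y^{-1}t^n=\Phi^n(y)^{-1}$ or $t^nxt^{-n}=\Phi^{-n}(x)$. Hence the area is at least $\lambda^n/C$. The matching upper bound was recalled in Section~\ref{s:growth}.
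\end{proof}

\section{Sheared medians}\label{s:median}

Write $\|g\|$ for word length in $M_\Phi$. For $g\in A$, this can be exponentially smaller than $|g|$. The aim of this section is the following result.

\begin{proposition}\label{p:key}
Suppose $\Phi\in\Aut^0(A)$, and $\Phi_{ab}$ is unipotent on $\Z^{U(v)}$ for every dominant $v$.
\begin{enumerate}
\item There is a bijection $\theta:A\to A$, permuting the cosets of $A_\Delta$ for every stable $\Delta$, such that the median $\mu(x,y,z)=\theta^{-1}m(\theta x,\theta y,\theta z)$ satisfies
$$\|\mu(x,y,z)\|\ \le\ \poly(\|x\|+\|y\|+\|z\|).$$
\item Suppose $\Delta$ is stable and $s\in tA$ normalizes $A_\Delta$. Then every $g\in A_\Delta$ is represented by a word on $\Delta\cup\{s\}$ of length $\poly(\|g\|)$.
\end{enumerate}
\end{proposition}

\subsection{Bounded cancellation}
Our first lemma is a quantitative form of the fact that untwisted automorphisms coarsely preserve medians \cite{F1}. We need it for maps that are not homomorphisms.

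\begin{lemma}\label{l:bcc}
Let $K\ge1$, and let $f:A\to A$ be a bijection such that $f$ and $f^{-1}$ are $K$-Lipschitz. Suppose that, for every $v\in V$, the preimage of every coset of $A_{\lk(v)}$ is within Hausdorff distance $K$ of a coset of $A_{\lk(v)}$. Then for all $x,y,z\in A$,
$$d\big(f(m(x,y,z)),\,m(fx,fy,fz)\big)\ \le\ 6|V|K^3.$$
\end{lemma}

\begin{proof}
Let $o=m(x,y,z)$, and let $H$ be a hyperplane separating $f(o)$ from $m(fx,fy,fz)$. Let $v$ be its label, and let $Y'$ be the coset of $A_{\lk(v)}$ at which its dual edges start. Choose a coset $Y$ within Hausdorff distance $K$ of $f^{-1}(Y')$.

The hyperplane $H$ separates $f(o)$ from at least two of $fx,fy,fz$, say the first two. Take a geodesic from $x$ through $o$ to $y$. Each of its two halves contains an edge whose endpoints are sent to opposite sides of $H$. So there are vertices $x'$ and $y'$, one in each half, whose images are within $K$ of $Y'$. Then $x'$ and $y'$ are within $K^2+K$ of $Y$. As $Y$ is convex, the distance from a point to $Y$ is the number of hyperplanes separating them. Any hyperplane separating $o$ from $Y$ separates $x'$ or $y'$ from $Y$. So $d(o,Y)\le2K^2+2K$, and therefore $d(f(o),Y')\le5K^3$.

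The hyperplanes $H$ with a given label are pairwise disjoint, and so are nested. The estimate for the one furthest from $f(o)$ shows that there are at most $5K^3+1$ of them.
\end{proof}

\subsection{Shears}
Call a map $\omega:\Z^V\to\Z^V$ \emph{triangular} if $\omega(0)=0$ and, for each $v$, the coordinate $\omega(\xi)_v$ depends only on the restriction $\xi|_{D(v)}$. It need not be linear. We give $\Z^V$ the $\ell^1$-metric.

\begin{lemma}\label{l:shear}
Suppose $\omega$ is a bijection and $\omega^{\pm1}$ are triangular and $K$-Lipschitz. Then there is a bijection $\hat\omega:A\to A$ fixing $1$ such that $\hat\omega^{\pm1}$ are $K$-Lipschitz, $\overline{\hat\omega(g)}=\omega(\bar g)$ for all $g$, and $\hat\omega$ permutes the cosets of $A_\Delta$ for every stable $\Delta$.
\end{lemma}

\begin{proof}
For $u\in V$, the vector $\omega(\xi+\bar u)-\omega(\xi)$ lies in $\Z^{U(u)}$. Since $U(u)$ is a clique, we can regard it as an element of $A_{U(u)}$. Define $\hat\omega$ by
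$$\hat\omega(1)=1,\qquad \hat\omega(gu)=\hat\omega(g)\cdot\big(\omega(\bar g+\bar u)-\omega(\bar g)\big).$$
Around a relator $[u,u']$, the four increments lie in the abelian group $A_{U(u)\cup U(u')}$ and sum to zero. So $\hat\omega$ is well defined. It is $K$-Lipschitz and lifts $\omega$. It maps cosets of $A_\Delta$ into cosets of $A_\Delta$ whenever $U(u)\subseteq\Delta$ for all $u\in\Delta$. This holds for stable $\Delta$ and for $\Delta=U(u)$.

Apply the same construction to $\omega^{-1}$. A composite of the two lifts, in either order, fixes $1$ and lifts the identity of $\Z^V$. Its increment along an edge labeled $u$ lies in $A_{U(u)}$ and abelianizes to $\bar u$, so equals $u$. Thus the two lifts are mutually inverse.
\end{proof}

\begin{lemma}\label{l:levels}
Under the hypotheses of Proposition~\ref{p:key}, there are bijections $\theta_n:A\to A$, for $n\in\Z$, with the following properties. Each $\theta_n$ fixes $1$ and permutes the cosets of $A_\Delta$ for all stable $\Delta$. The maps $\theta_n^{\pm1}$ are $\poly(n)$-Lipschitz. The map $f_n=\theta_{n+1}\Phi\theta_n^{-1}$ satisfies the hypotheses of Lemma~\ref{l:bcc} with $K=\poly(n)$.
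\end{lemma}

\begin{proof}
\textbf{I. Linear maps.} Let $v$ be dominant. By Lemma~\ref{l:stable}(3), $\Phi_{ab}$ preserves $\Z^{\st(v)}$ and $\Z^{\st(v)-D(v)}$. So it induces an automorphism $T_v$ of the quotient $\Z^{D(v)}$. The subgroup $\Z^{[v]}$ is the image of $\Z^{U(v)}$ in this quotient, so $T_v$ restricts to a unipotent automorphism of it.

Let $\Pi_v$ be the projection of $\Q^{D(v)}$ onto the generalized $1$-eigenspace of $T_v$, along its $T_v$-invariant complement. Then $\Pi_v$ commutes with $T_v$ and fixes $\Z^{[v]}$ pointwise, and the entries of $T_v^{-n}\Pi_v$ are polynomials in $n$. Define linear maps $L_n:\Q^V\to\Q^V$ by
$$L_n(\xi)_v=\begin{cases}\big(T_v^{-n}\Pi_v(\xi|_{D(v)})\big)_v&\text{if $v$ is dominant,}\\ \xi_v&\text{otherwise.}\end{cases}$$
For dominant $v$,
\begin{equation}\label{e:L}
L_{n+1}(\Phi_{ab}\,\xi)_v=L_n(\xi)_v\qquad\text{for all }\xi\in\Z^{\st(v)}.
\end{equation}

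\textbf{II. Rounding.} The data $D(v)$, $T_v$ and $\Pi_v$ depend only on $[v]$. So, for every $v$, the vector $L_n(\xi)|_{[v]}$ is the image of $\xi|_{[v]}$ under an element of $\GL(\Z^{[v]})$, plus a rational linear function of $\xi|_{D(v)-[v]}$. In particular $L_n$ is block triangular with determinant $\pm1$, and $L_n^{\pm1}$ have entries of size $\poly(n)$.

Let $\omega_n(\xi)=\lfloor L_n(\xi)\rfloor$, rounding each coordinate down. This map is triangular. Given $\xi|_{D(v)-[v]}$, the map $\xi|_{[v]}\mapsto\omega_n(\xi)|_{[v]}$ is a bijection of $\Z^{[v]}$. Solving one class $[v]$ at a time, in order of inclusion of stars, we see that $\omega_n$ is a bijection of $\Z^V$ with triangular inverse. The maps $\omega_n^{\pm1}$ are uniformly within $\poly(n)$ of $L_n^{\pm1}$, so they are $\poly(n)$-Lipschitz on $\Z^V$. Put $\theta_n=\hat\omega_n$.

\textbf{III. Cosets.} Only the coset condition on $f_n$ remains. If $\Delta$ is stable, then $\Phi^{-1}(A_\Delta)$ is conjugate to $A_\Delta$. So $\Phi^{-1}$ sends each coset of $A_\Delta$ to within bounded Hausdorff distance of a coset of $A_\Delta$, and $f_n^{-1}$ does the same with error $\poly(n)$. Taking $\Delta=\lk(v)$ deals with non-dominant $v$.

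Let $v$ be dominant and write $e(g)=\bar g_v$. Let $Z'$ be a coset of $A_{\st(v)}$, and choose a coset $Z$ of $A_{\st(v)}$ within Hausdorff distance $\poly(n)$ of $f_n^{-1}(Z')$. For $g\in Z$ and $h=\theta_n^{-1}(g)$,
$$e(g)=\lfloor L_n(\bar h)_v\rfloor,\qquad e(f_ng)=\lfloor L_{n+1}(\Phi_{ab}\bar h)_v\rfloor.$$
As $g$ ranges over $Z$, the vector $\bar h$ stays in one coset of $\Z^{\st(v)}$. So by \eqref{e:L} there is an integer $\kappa$ with $|e(f_ng)-e(g)-\kappa|\le2$ for all $g\in Z$.

Since $A_{\st(v)}=A_{\lk(v)}\times\langle v\rangle$, the cosets of $A_{\lk(v)}$ in $Z$ and $Z'$ are the level sets $Z_j$ and $Z'_j$ of $e$. A point within $r$ of $Z$, at which $e$ is within $r$ of $j$, is within $3r$ of $Z_j$, and likewise for $Z'$. It follows that $f_n(Z_j)$ lies within $\poly(n)$ of $Z'_{j+\kappa}$. Conversely, if $g'\in Z'_{j+\kappa}$, then $f_n^{-1}(g')$ is within $\poly(n)$ of some $g\in Z$, and $|e(g)-j|\le\poly(n)$. So $f_n^{-1}(Z'_{j+\kappa})$ is within Hausdorff distance $\poly(n)$ of $Z_j$.
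\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}
Let $d_n(x,y)=|\Phi^n(x^{-1}y)|$. Since $g=t^n\Phi^n(g)t^{-n}$,
\begin{equation}\label{e:dn}
\|x^{-1}y\|\ \le\ 2|n|+d_n(x,y).
\end{equation}
Call $x,x'$ an \emph{$N$-step} if $d_k(x,x')=1$ for some $|k|\le N$. A word of length at most $N$ representing $g\in A$ is freely equal to a product of at most $N$ words $t^ku^{\pm1}t^{-k}$ with $u\in V$ and $|k|\le N$. So $1$ is joined to $g$ by at most $N$ $N$-steps.

Put $F_n=\theta_n\Phi^n$. This is a $\poly(n)$-bi-Lipschitz bijection $(A,d_n)\to(A,d)$, and $F_{n+1}=f_nF_n$.

(1) Let $\mu_n(x,y,z)=F_n^{-1}m(F_nx,F_ny,F_nz)$, and take $\theta=\theta_0$, so that $\mu=\mu_0$. Each $\mu_n$ is $\poly(n)$-Lipschitz for $d_n$. Lemmas~\ref{l:bcc} and~\ref{l:levels} give
$$d_{n+1}\big(\mu_n(x,y,z),\mu_{n+1}(x,y,z)\big)\le\poly(n)\qquad\text{for all }x,y,z.$$
Suppose $d_k(x,x')=1$ with $|k|\le N$. Consider the sequence
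$$\mu_0(x,y,z),\ \dots,\ \mu_k(x,y,z),\ \mu_k(x',y,z),\ \dots,\ \mu_0(x',y,z).$$
Consecutive terms are at $d_n$-distance $\poly(N)$ for some $|n|\le N$. By \eqref{e:dn}, the two ends are at distance $\poly(N)$ in $M_\Phi$. If $\|x\|,\|y\|,\|z\|\le N$, then we can pass from $(1,1,1)$ to $(x,y,z)$ by at most $3N$ $N$-steps, each in one variable. This proves (1).

(2) We project in each level, as Mutanguha does for free-by-cyclic groups \cite[Lemma 4.1]{M}. Replacing $t$ by $s$ leaves $\Phi_{ab}$ unchanged and changes $\|\cdot\|$ by a bounded factor. So assume $s=t$. Then every $F_n$ and $f_n$ preserves $A_\Delta$. Let $\pi$ be the nearest point projection to $A_\Delta$, and put $\pi_n=F_n^{-1}\pi F_n$. This map is $\poly(n)$-Lipschitz for $d_n$.

Given $x\in A$, let $o=\pi(x)$ and $o'=f_n^{-1}\pi f_n(x)$. Both lie in $A_\Delta$, so $m(x,o,o')=o$ and $m(f_nx,f_no,f_no')=f_no'$. Lemma~\ref{l:bcc} gives $d(f_n\pi x,\pi f_nx)\le\poly(n)$. Applying this to $F_nx$ yields $d_{n+1}(\pi_nx,\pi_{n+1}x)\le\poly(n)$.

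Now let $g\in A_\Delta$ and $N=\|g\|$. As in (1), we can join $1=\pi_0(1)$ to $g=\pi_0(g)$ by $\poly(N)$ points of $A_\Delta$, with consecutive points at $d_n$-distance $\poly(N)$ for some $|n|\le N$. For $x,y\in A_\Delta$, the word that witnesses \eqref{e:dn} uses only $\Delta\cup\{t\}$. This proves (2). \qed

\section{Mapping tori of direct products and free products}\label{s:products}

We will prove two statements about $A_\Gamma$ together, by induction on the number of vertices.
\begin{enumerate}
\item[(G)] Every automorphism grows polynomially or exponentially.
\item[(D)] If $\Phi$ has no exponential pair, then $\delta_\Phi$ is polynomially bounded.
\end{enumerate}
For the forward growth of conjugacy classes, the dichotomy in (G) is a theorem of Fioravanti \cite{F2}. We need it for elements, and for $\Phi$ and $\Phi^{-1}$ simultaneously, so we include the short extra arguments.

Both statements are clear for one vertex. From here to the end of Section~\ref{s:irred}, assume that $\Gamma$ has at least two vertices and that (G) and (D) hold for all smaller graphs. Having an exponential pair is unaffected by powers and by inner automorphisms, so we may assume that $\Phi\in\Aut^0(A)$ and pass to further powers at will. Note also that if an automorphism in the outer class of $\Phi$ preserves $A_\Delta$, then an exponential pair for its restriction is one for $\Phi$.

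\subsection{Direct products}

\begin{proposition}\label{p:join}
If $\Gamma$ is a join, then \textup{(G)} and \textup{(D)} hold.
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be the set of vertices adjacent to all others. Write $\Gamma$ as the join of $\Gamma_0$ and graphs $\Gamma_1,\dots,\Gamma_r$ that are not joins. Then $A=A_0\times\dots\times A_r$, with center $A_0$. If $u\le w$ and $w\in\Gamma_j$ with $j\ge1$, then $u\in\Gamma_j$, since otherwise $\Gamma_j\subseteq\st(w)$ and $w$ would be central. So $\Gamma_0$ and each $\Gamma_0\cup\Gamma_i$ are stable. The subgroups they generate are normal, so $\Phi$ preserves them. Thus $\Phi$ restricts to $\phi_0\in\Aut(A_0)$ and induces $\phi_1\times\dots\times\phi_r$ on $A/A_0$. Each $\phi_i$ grows polynomially or exponentially.

If some $\phi_i$ grows exponentially, then so does $\Phi$. Otherwise all eigenvalues of the block triangular matrix $\Phi_{ab}$ have modulus one, so $\Phi_{ab}$ grows polynomially. The length of $g\in A$ is at most the sum of the lengths of its images in $A/A_0$ and $\Z^V$. So $\Phi$ grows polynomially. This proves (G).

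Suppose $\Phi$ has no exponential pair. Then $\phi_0$ does not grow exponentially, so we may assume that it is unipotent. For $i\ge1$, an exponential pair $P,Q$ for $\phi_i$ would give the pair $A_0\times P$, $A_0\times Q$ for $\Phi$. So $\delta_{\phi_i}$ is polynomially bounded. If $\phi_i$ and $\phi_j$ both grew exponentially, with $i\neq j$, then $A_0\times A_i$ and $A_0\times A_j$ would be an exponential pair. So we may assume that the automorphism induced on $B=A_2\times\dots\times A_r$ grows polynomially.

We claim that $M_\Phi/A_0$ has polynomially bounded Dehn function. This is clear if $r=0$. Otherwise $M_\Phi/A_0=(A_1\times B)\rtimes\Z$, and we shuffle as in \cite[Section 7]{PR}. Given a word of length $n$ representing the identity, move its $B$-letters to the right-hand end. Each time the moving $B$-word passes a letter $t^{\pm1}$, replace it by a geodesic in $B$. Its length stays $\poly(n)$, so the total cost is $\poly(n)$. What remains is a word of length at most $n$ that is trivial in $M_{\phi_1}$, followed by a word of length $\poly(n)$ that is trivial in $B$. This proves the claim.

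Since $\phi_0$ is unipotent, $M_\Phi$ is obtained from $M_\Phi/A_0$ by finitely many central extensions with kernel $\Z$. By the electrostatic model of Gersten and Riley (\cite{GR}; see \cite[Section 4]{PR}), if words of length $n$ in a group bound diagrams of area at most $f(n)$ and diameter at most $g(n)$, then such an extension has Dehn function $\preceq f(n)(g(n)+1)+n^2$. One can always take $g(n)=Cf(n)+n$. So each extension preserves polynomial boundedness, and (D) follows.
\end{proof}

\subsection{Free products}
A \emph{free factor system} of $G$ is the set $\mathcal H$ of conjugacy classes of the nontrivial subgroups $H_i$ in a decomposition $G=H_1*\dots*H_r*F_k$. Its \emph{complexity} is $(k,r)$, ordered lexicographically. It is \emph{sporadic} if $(k,r)$ is $(0,2)$ or $(1,1)$. An automorphism preserving $\mathcal H$ is \emph{fully irreducible} relative to $\mathcal H$ if no positive power preserves a proper free factor system strictly above $\mathcal H$.

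\begin{theorem}[Dahmani--Li, Guirardel--Horbez]\label{t:DL}
Let $G$ be finitely generated, and let $\mathcal H$ be a non-sporadic free factor system with $k+r\ge2$. Suppose $\Phi$ is fully irreducible relative to $\mathcal H$. Then the mapping torus of some positive power of $\Phi$ is hyperbolic relative to the mapping tori of the $H_i$ and of finitely many infinite cyclic subgroups. Moreover, some conjugacy class grows exponentially under iteration of $\Phi$.
\end{theorem}

Relative hyperbolicity is \cite[Corollary 2.3]{DL}, and the description of the peripheral subgroups rests on \cite{GH}. All the assertions are set out in \cite[Section 3.2]{AGH}. The induction in the next lemma follows the scheme of \cite{DL,AGH}.

\begin{lemma}\label{l:free}
Let $G=G_1*\dots*G_r*F_k$ be finitely presented. Suppose $\Phi\in\Aut(G)$ preserves the conjugacy class of each $G_i$, and let $\phi_i\in\Aut(G_i)$ be the restriction of a suitable representative of its outer class.
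\begin{enumerate}
\item If each $\phi_i$ grows polynomially or exponentially, then so does $\Phi$.
\item If each $\delta_{\phi_i}$ is polynomially bounded, then so is $\delta_\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on the complexity $(k,r)$. There is nothing to prove if $k+r\le1$. Otherwise, after passing to a power, $\Phi$ is fully irreducible relative to a proper free factor system $\mathcal H$ such that each $G_i$ is conjugate into some $H_j$, and $\Phi$ preserves the conjugacy class of each $H_j$. The decomposition that $H_j$ inherits has smaller complexity (see \cite[Lemmas 1.1 and 1.4]{DL}). So the lemma holds for the restrictions to the $H_j$.

Suppose $\mathcal H$ is not sporadic. Theorem~\ref{t:DL} applies to both $\Phi$ and $\Phi^{-1}$, so $\Phi$ grows exponentially. A relatively hyperbolic group has polynomially bounded Dehn function if its peripheral subgroups do \cite{Fa,O}, which gives (2).

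Suppose $\mathcal H$ is sporadic. Its Bass--Serre tree is invariant under $\Phi$ (see \cite[Section 3.1]{AGH}). After squaring $\Phi$ and changing the representative, we are in one of two situations:
\begin{itemize}
\item $G=H_1*H_2$, and $\Phi$ preserves both factors;
\item $G=H_1*\langle e\rangle$, and $\Phi$ preserves $H_1$ and sends $e$ to $eh$ for some $h\in H_1$.
\end{itemize}
If $\Phi$ grows exponentially on some $H_j$, then it does so on $G$. If it grows polynomially on each $H_j$, then it does so on $G$. This gives (1).

The group $M_\Phi$ is either the amalgam of the mapping tori of $H_1$ and $H_2$ along $\langle t\rangle$, or the HNN-extension of the mapping torus of $H_1$ given by $e^{-1}te=th^{-1}$. Reduce a word of length $n$ representing the identity using the normal form theorem. This takes at most $n$ steps, each replacing a subword in a vertex group by a power of a generator of an edge group and carrying that power across the edge. The exponent is the exponent sum of $t$ in the part of the original word that has been replaced. So all the words that arise have length $O(n)$, and each step costs $\poly(n)$.
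\end{proof}

\begin{corollary}\label{c:disc}
If $\Gamma$ is disconnected, then \textup{(G)} and \textup{(D)} hold.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:free}, taking the $G_i$ to be the RAAGs on the components with at least two vertices. These components are stable and are smaller than $\Gamma$.
\end{proof}

\section{Mapping tori of the remaining RAAGs}\label{s:irred}

Suppose now that $\Gamma$ is connected and is not a join. Let $\cS$ be the set of nonempty proper stable subsets of $V$. It contains the maximal joins, and is closed under nonempty intersections. It is also closed under $\Delta\mapsto\Delta\cup\Delta^\perp$, since $\Gamma$ is not a join.

\subsection{Rewriting words}
Say that $s,s'\in tA$ are \emph{linked via} $\Delta\in\cS$ if both normalize $A_\Delta$ and $s^{-1}s'\in A_\Delta$. In that case $s^{-k}s'^k\in A_\Delta$ for all $k$. Two elements of $tA$ that normalize the same $A_\Lambda$, with $\Lambda\in\cS$, are linked via $\Lambda\cup\Lambda^\perp$.

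Using Lemma~\ref{l:stable}(1), choose for each pair $\Lambda\subseteq\Delta$ in $\cS$ an element $s_{\Lambda,\Delta}\in tA$ normalizing both $A_\Lambda$ and $A_\Delta$. Let $\Sigma$ be the finite set of these elements. Changing $\Phi$ within its outer class, we may assume that $t=s_{J,J}$ for some maximal join $J$. We add $\Sigma$ to the generating set of $M_\Phi$.

If maximal joins $J$ and $J'$ have nonempty intersection $\Lambda$, then consecutive terms of $s_{J,J},\,s_{\Lambda,J},\,s_{\Lambda,J'},\,s_{J',J'}$ are linked. Every edge of $\Gamma$ lies in a maximal join, and $\Gamma$ is connected. So for each $u\in V$ there is a sequence $t=s_0,s_1,\dots,s_e$ in $\Sigma$ in which consecutive terms are linked and $s_e$ normalizes $A_J$ for a maximal join $J\ni u$. For $k\in\Z$ we have the free equality
\begin{equation}\label{e:tel}
t^{-k}ut^k=(s_0^{-k}s_1^k)\cdots(s_{e-1}^{-k}s_e^k)\,(s_e^{-k}us_e^k)\,(s_e^{-k}s_{e-1}^k)\cdots(s_1^{-k}s_0^k).
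\end{equation}
The number of brackets does not depend on $k$. Each bracket represents an element of some $A_\Delta$ with $\Delta\in\cS$, and has length $O(|k|+1)$ in $A_\Delta\rtimes\langle s\rangle$ for some $s\in\Sigma$.

\begin{lemma}\label{l:G}
Statement \textup{(G)} holds.
\end{lemma}

\begin{proof}
If some $s\in\Sigma$ acts with exponential growth on an $A_\Delta$ that it normalizes, with $\Delta\in\cS$, then $\Phi$ grows exponentially. Otherwise all these actions grow polynomially, by induction. Then each bracket in \eqref{e:tel} has length $\poly(k)$ in $A$, and so does $\Phi^k(u)$.
\end{proof}

\subsection{Filling polygons}
Assume that $\Phi$ has no exponential pair. For dominant $v$, the set $U(v)$ is a stable clique, so $\Phi_{ab}$ does not grow exponentially on $\Z^{U(v)}$. Passing to a power before making the choices above, we may assume that Proposition~\ref{p:key} applies.

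For $\Delta\in\cS$, let $N_\Delta$ be the normalizer of $A_\Delta$ in $M_\Phi$. It is generated by the set $Y_\Delta$ consisting of $\Delta\cup\Delta^\perp$ and the elements of $\Sigma$ that normalize $A_\Delta$. It is the mapping torus of an automorphism of the smaller RAAG $A_{\Delta\cup\Delta^\perp}$ that has no exponential pair. So, by induction, $N_\Delta$ has polynomially bounded Dehn function.

\begin{lemma}\label{l:compat}
Let $\Delta,\Delta'\in\cS$. Suppose a word $w$ on $Y_\Delta$ and a word $w'$ on $Y_{\Delta'}$ represent the same element $g\in A_\Delta\cap A_{\Delta'}$. Then $w$ can be converted to $w'$ at cost $\poly(|w|+|w'|)$.
\end{lemma}

\begin{proof}
We have $g\in A_\Lambda$, where $\Lambda=\Delta\cap\Delta'$. If $\Lambda$ is empty, then $g=1$, and we fill $w$ in $N_\Delta$ and $w'$ in $N_{\Delta'}$. Otherwise, Proposition~\ref{p:key}(2) gives words $w_1$ on $\Lambda\cup\{s_{\Lambda,\Delta}\}$ and $w_2$ on $\Lambda\cup\{s_{\Lambda,\Delta'}\}$ that represent $g$ and have length $\poly(|w|)$. Convert $w$ to $w_1$ in $N_\Delta$, then $w_1$ to $w_2$ in $N_\Lambda$, and then $w_2$ to $w'$ in $N_{\Delta'}$.
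\end{proof}

A \emph{polygon} is a sequence $x_0,x_1,\dots,x_r=x_0$ in $A$ such that each $x_{i-1}^{-1}x_i$ lies in $A_{\Delta_i}$ for some $\Delta_i\in\cS$. Its \emph{size} is $n=r+\max_i\|x_i\|$. By Proposition~\ref{p:key}(2), we can label the $i$th side by a word on $Y_{\Delta_i}$ of length $\poly(n)$ representing $x_{i-1}^{-1}x_i$. The \emph{area} of the polygon is the area of the resulting loop in $M_\Phi$.

By Lemma~\ref{l:compat}, changing the $\Delta_i$ or the labels alters the area by $\poly(n)$. This has two consequences. First, we can glue fillings of polygons along common sides at polynomial cost per side. Second, a polygon that lies in one coset of some $A_\Delta$, with $\Delta\in\cS$, has area $\poly(n)$, since it can be labeled and filled in $N_\Delta$. Call such a polygon \emph{elementary}.

\begin{lemma}\label{l:polygon}
Every polygon of size $n$ has area $\poly(n)$.
\end{lemma}

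\begin{proof}
Let $\mu$ be the median of Proposition~\ref{p:key}(1). Because $\theta$ permutes the cosets of $A_\Delta$ for stable $\Delta$, properties (M1)--(M3) hold for $\mu$ and all $\Delta\in\cS$.

\textbf{I. Polygons with at most four sides.} Let $S$ be the $\mu$-subalgebra generated by the vertices. The free median algebra on four generators is finite. So $S$ has boundedly many elements, and each is obtained from the vertices by boundedly many applications of $\mu$. By Proposition~\ref{p:key}(1), $\|x\|\le\poly(n)$ for all $x\in S$.

Let $X$ be the CAT(0) cube complex with vertex set $S$. Replace each side $x_{i-1},x_i$ of the polygon by a geodesic edge path in $X$. By (M2), this path lies in $x_{i-1}A_{\Delta_i}$, so together with the side it forms an elementary polygon. The resulting loop in $X$ can be filled with boundedly many $2$-cells, since $X$ is simply connected and has bounded size. By (M3), the vertices of each $2$-cell form an elementary polygon. So we have cut our polygon into boundedly many elementary polygons of size $\poly(n)$.

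\textbf{II. The general case.} We use a grid of medians, as in Bowditch's proof of the quadratic isoperimetric inequality for coarse median spaces \cite{Bo}. Put
$$y_{i,j}=\mu(x_0,x_i,x_j)\qquad(0\le i\le j\le r).$$
Then $y_{i,i}=x_i$ and $y_{0,j}=y_{i,r}=x_0$, and $\|y_{i,j}\|\le\poly(n)$. By (M1), the points $y_{i-1,j}$ and $y_{i,j}$ lie in one coset of $A_{\Delta_i}$, and $y_{i,j-1}$ and $y_{i,j}$ lie in one coset of $A_{\Delta_j}$. So the grid cuts our polygon into the triangles $y_{i-1,i-1},y_{i-1,i},y_{i,i}$ and, for $i<j$, the quadrilaterals $y_{i-1,j-1},y_{i-1,j},y_{i,j},y_{i,j-1}$. There are at most $r^2$ of these, and Step I applies to each.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Continue with the assumptions of this section. Let $w$ be a word of length $n$ on $V\cup\{t\}$ representing the identity. It is freely equal to a product of at most $n$ words $t^{-k}u^{\pm1}t^k$ with $|k|\le n$. Substituting \eqref{e:tel} turns it, at no cost, into a labeling of a polygon of size $O(n^2)$. By Lemma~\ref{l:polygon}, $\Area(w)\le\poly(n)$.

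So (D) holds when $\Gamma$ is connected and not a join. With Lemma~\ref{l:G}, Proposition~\ref{p:join} and Corollary~\ref{c:disc}, this completes the induction. The theorem is the conjunction of (D) and Lemma~\ref{l:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Suppose $P,Q,\Psi$ are as in the definition of an exponential pair. We may assume that $\Psi\in\Aut^0(A)$. If $P$ and $Q$ were both nonabelian, then $A$ would contain $F_2\times F_2$, and so $\Gamma$ would have an induced $4$-cycle \cite{K}. So we may assume that $P$ is conjugate to $A_\Delta$ for a clique $\Delta$. The action of $\Psi$ on $P$ is then that of $\Psi_{ab}$ on $\Z^\Delta$. On a clique, $\le$ is inclusion of stars, which is a partial order by hypothesis. So this action is triangular, and its eigenvalues are $\pm1$. It cannot grow exponentially.
\end{proof}

\section{Mapping tori of $A=\langle a,b,c,d\mid[a,b],[b,c],[c,d]\rangle$}\label{s:path}

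\subsection{Automorphisms of $A$}
The complement of each star is connected, so all partial conjugations are inner. The transvections are $a\mapsto ab$, $a\mapsto ac$, $d\mapsto dc$ and $d\mapsto db$. They generate the group of all $\Phi$ displayed in Theorem~\ref{t:path}. The finite group generated by the inversions and the graph symmetry normalizes the image of this group in $\Out(A)$. The only point to check is that $a\mapsto ca$ and $a\mapsto ac$ differ by conjugation by $c$, and similarly for $d$ and $b$. So that image has finite index, which is the first assertion of Theorem~\ref{t:path}.

Identify $b^xc^yt^{-h}$ with $(x,y,h)\in\Z^3$. Then $M_\Phi$ is the double HNN-extension of $\Z^3$ given by
\begin{equation}\label{e:hnn}
a^{-1}(x,0,h)\,a=(x+ph,\,kh,\,h),\qquad d^{-1}(0,y,h)\,d=(lh,\,y+qh,\,h).
\end{equation}
There is a symmetry exchanging $(a,b,x,p,k)$ with $(d,c,y,q,l)$, and each statement below has a mirror image.

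An \emph{$a$-pinch} is a word $a^{\mp1}ua^{\pm1}$ in which $u$ represents an element of the appropriate edge group, so that the whole word has its value in $\Z^3$. Define $d$-pinches likewise. By Britton's Lemma, every word with value in $\Z^3$ is a concatenation of pinches and letters $b^{\pm1},c^{\pm1},t^{\pm1}$. A word of length $m$ with value $(x,y,h)$ has $|h|\le m$. If it is an $a$-pinch, or the word $u$ inside one, then $|y|\le|k|m$. If it is a $d$-pinch, then $|x|\le|l|m$.

\subsection{From distortion to area}
Let $R_b(n)$ and $R_c(n)$ be the least numbers such that every word of length $m\le n$ with value $(x,y,h)\in\Z^3$ satisfies
$$|x|\le mR_b(n),\qquad |y|\le mR_c(n).$$
These functions are nondecreasing and at least $1$. The next lemma uses straight segments, as Brady and Bridson do for snowflake groups \cite{BB}.

\begin{lemma}\label{l:up}
$\delta_\Phi(n)\preceq n^2R_b(n)R_c(n)$.
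\end{lemma}

\begin{proof}
For $v\in\Z^3$, let $\sigma(v)$ be a geodesic word on $b,c,t$ that stays uniformly close to the segment from $0$ to $v$. Approximating a Euclidean triangle in the cubical lattice shows that converting $\sigma(v)\sigma(v')$ to $\sigma(v+v')$ costs at most $C(|v\wedge v'|+|v|+|v'|)$. If $v$ lies in an edge group, then $\sigma(v)$ fellow-travels a word on the generators of that group. The maps \eqref{e:hnn} are linear, so converting a pinch around $\sigma(v)$ to a $\sigma$-word costs at most $C|v|$.

By Britton's Lemma, these two moves reduce any word $w$ of length $n$ representing the identity to the empty word. Each $\sigma$-word that arises has the same value as the subword of $w$ that it has replaced. Merging $\sigma$-words that have replaced subwords of lengths $m$ and $m'$ therefore costs at most $Cmm'R_b(n)R_c(n)$. The sum of $mm'$ over all merges is at most $n^2$, as each pair of letters is counted at most once. There are at most $n$ pinches, and each costs at most $CnR_b(n)R_c(n)$.
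\end{proof}

\begin{lemma}\label{l:down}
If words $w_b$ and $w_c$ represent $b^N$ and $c^{N'}$, then $\Area(w_bw_cw_b^{-1}w_c^{-1})\ge|NN'|/C$.
\end{lemma}

\begin{proof}
The splitting \eqref{e:hnn} gives a free cocompact action of $M_\Phi$ on a contractible tree of spaces. It consists of copies of $\R^3$ joined by $a$-slabs and $d$-slabs $\R^2\times[0,1]$. Each copy of $\R^3$ has coordinates $x,y,h$, defined up to translation.

We define a $2$-form $\eta$, working outwards from the base copy of $\R^3$, where we put $\eta=\dd x\wedge\dd y$. On each slab, pull back the form from the boundary plane nearer to the base. On a copy of $\R^3$ entered through an $a$-slab, use the unique multiple of $\dd x\wedge\dd h$ that agrees with the form on that slab. On a copy entered through a $d$-slab, use a multiple of $\dd y\wedge\dd h$.

The form $\dd x\wedge\dd h$ is preserved by the first map in \eqref{e:hnn} and vanishes on the planes where $d$-slabs are attached. The mirror statement holds for $\dd y\wedge\dd h$. So beyond the first slab, each coefficient either persists or becomes zero. Thus $\eta$ is bounded. It is closed on each piece, it agrees where pieces meet, and it is invariant under the stabilizer $\Z^3$ of the base copy.

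By Stokes' Theorem, all $2$-chains spanning our loop give the same integral of $\eta$. One such chain consists of an $N\times N'$ rectangle in the base copy, two oppositely oriented $\Z^3$-translates of a filling of $w_bb^{-N}$, and two such translates of a filling of $w_cc^{-N'}$. The contributions of the translates cancel, leaving $\pm NN'$. Each face of a van Kampen diagram contributes at most $C$.
\end{proof}

\subsection{Distortion upper bounds}

\begin{lemma}\label{l:rec}
We have $R_b(n)\le C+|p|n$. If $k\ne0$, then also
$$R_b(n)\ \le\ C+\left|\frac pk\right|\max_{m\le n}\min\left\{R_c(m),\,\frac{Cn}m\right\}.$$
\end{lemma}

\begin{proof}
It suffices to bound $|x|/n'$ for an $a$-pinch $w$ of length $n'\le n$ and value $(x,y,h)$. Decompose the word inside $w$ into pinches and letters, and continue recursively inside the $a$-pinches only. This exhibits $w$ as a nested family of $a$-pinches together with \emph{leaves}, which are $d$-pinches or letters $b^{\pm1},c^{\pm1},t^{\pm1}$. Let the $i$th leaf have length $m_i$ and value $(x_i,y_i,h_i)$. Then $\sum m_i\le n'$ and $\sum|x_i|\le Cn'$.

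There are at most $n'$ $a$-pinches, and each conjugation changes the first coordinate by at most $|p|n$. This gives the first bound.

Now let $k\neq0$. Conjugation by $a$ preserves $kx-py$, so $kx-py=\sum(kx_i-py_i)$. Since $|y|\le|k|n'$,
$$|x|\ \le\ Cn'+|p/k|\,\Big|\sum y_i\Big|.$$
Group the leaves according to the innermost $a$-pinch $a^{\mp1}ua^{\pm1}$ containing them. The sum of the $y_i$ over one group is the second coordinate of $u$ minus those of the $a$-pinches in the decomposition of $u$. So its absolute value is at most $2|k|n$. It is also at most the sum of the $|y_i|$ over the group. Hence
$$\Big|\sum y_i\Big|\ \le\ \sum\min\{|y_i|,\,2|k|n\}\ \le\ \sum m_i\min\{R_c(m_i),\,2|k|n/m_i\},$$
and the second bound follows.
\end{proof}

Suppose now that $pqkl\ne0$, and put $\gamma=\sqrt{|\rho|}$. For $\gamma\ge1$, define
$$r_j=\gamma^j,\quad E(n)=\exp\sqrt{\log|\rho|\log n}\quad\text{if }\gamma>1;\qquad r_j=j+1,\quad E(n)=\frac{\log n}{\log\log n}\quad\text{if }\gamma=1.$$
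We will use the following observation twice. Suppose $(N_j)$ is increasing and $\log N_j=\log(r_0\cdots r_{j-1})+O(j)$. Then, for large $j$,
\begin{equation}\label{e:E}
r_j\asymp E(n)\qquad\text{whenever } N_j\le n\le N_{j+1}.
\end{equation}
Indeed, if $\gamma>1$, then $\log n=\frac12j^2\log\gamma+O(j)$, so $j=\sqrt{2\log n/\log\gamma}+O(1)$. If $\gamma=1$, then $\log n=j\log j+O(j)$.

\begin{lemma}\label{l:R}
Suppose $pqkl\ne0$. If $-1<\rho\le1$, then $R_b$ and $R_c$ are bounded. Otherwise they are $O(E(n))$.
\end{lemma}

\begin{proof}
Let $R=\max\{|k/p|^{1/2}R_b,\ |l/q|^{1/2}R_c\}$. Lemma~\ref{l:rec} and its mirror image give a constant $C_0>0$ with
$$R(n)\ \le\ C_0+\gamma\max_{m\le n}\min\{R(m),\,C_0n/m\}.$$
If $\gamma<1$, then $R(n)\le C_0/(1-\gamma)$.

Suppose $\gamma\ge1$. Define
$$s_0=\max\{R(1),2C_0\},\qquad s_{j+1}=C_0+\gamma s_j,\qquad N_0=1,\qquad N_{j+1}=N_js_j/C_0.$$
We claim that $R(n)\le s_j$ for $n\le N_j$. Assume this for $j$, and let $n\le N_{j+1}$. If $m\le N_j$, then $R(m)\le s_j$. If $m>N_j$, then $C_0n/m\le s_j$. So $R(n)\le s_{j+1}$, proving the claim. Since $s_j\asymp r_j$, \eqref{e:E} gives $R(n)=O(E(n))$.

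Finally, suppose $\rho=1$. Then both maps in \eqref{e:hnn} preserve $kx-py$, which therefore extends to a homomorphism $M_\Phi\to\Z$. So a pinch of length $m$ has $|kx-py|\le Cm$. One of $|x|,|y|$ is $O(m)$, and hence both are.
\end{proof}

\subsection{Distortion lower bounds}
Continue to assume that $pqkl\neq0$. Write $|\cdot|$ for the $\ell^1$-norm, and extend word length from $\Z^3$ to $\R^3$ by
$$\ell(v)=\min_{z\in\Z^3}\big(\|z\|+|v-z|\big).$$
The function $\ell$ is subadditive and $1$-Lipschitz, and $\ell(0)=0$. The real linear extensions of the maps \eqref{e:hnn} change $\ell$ by a bounded amount, as one sees by rounding to a lattice point in the relevant plane.

Fix $K>0$. Call $\xi\in\R^2$ \emph{$B$-cheap} if
$$\ell(h\xi,h)\ \le\ Kh+B\sqrt h\qquad\text{for all real }h\ge0.$$
The point of the next lemma is that $K$ does not increase.

\begin{lemma}\label{l:cheap}
Suppose $\xi=(x,y)$ is $B$-cheap and $|y|\ge2|k|$. Then the two points of the line $\xi+\R(p,k)$ with second coordinates $0$ and $k$ are $B'$-cheap, where $B'=C(B\sqrt{|\xi|}+|\xi|)$.
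\end{lemma}

\begin{proof}
Call the points $\xi'$ and $\xi''$, with $\xi'$ the nearer to $\xi$. Then
$$\xi'=(1-\epsilon)\xi''+\epsilon\xi,\qquad\text{where }\ 2\le1/\epsilon\le C|\xi|,$$
and $|\xi'|,|\xi''|\le C|\xi|$. Put $f(h)=\ell(h\xi',h)$. One of $(h\xi',h)$ and $(h\xi'',h)$ is the image of the other under the first map in \eqref{e:hnn}, so their $\ell$-values differ by at most $C$. For $h\ge1$, subadditivity gives
$$f(h)\ \le\ f((1-\epsilon)h)+K\epsilon h+(B\sqrt\epsilon+C)\sqrt h.$$
Apply this to $h_i=(1-\epsilon)^ih$ for $i=0,1,\dots$, stopping when $h_i<1$. At that point $f(h_i)\le C|\xi|h_i\le C|\xi|\sqrt h$. Since $\sum\epsilon h_i\le h$ and $\sum\sqrt{h_i}\le2\sqrt h/\epsilon$, we get
$$f(h)\ \le\ Kh+\big(2B/\sqrt\epsilon+2C/\epsilon+C|\xi|\big)\sqrt h$$
for all $h\geq0$. This proves the lemma for $\xi'$. For $\xi''$, add $C\le C\sqrt h$ when $h\ge1$, and use $\ell(h\xi'',h)\le C|\xi|\sqrt h$ when $h<1$.
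\end{proof}

\begin{lemma}\label{l:E}
Suppose $|\rho|>1$ or $\rho=-1$. For all large $n$ there are $N,N'\asymp nE(n)$ such that $\|b^N\|$ and $\|c^{N'}\|$ are $O(n)$.
\end{lemma}

\begin{proof}
The projection in Lemma~\ref{l:cheap}, followed by its mirror image, can perform either of the moves
$$(0,y)\ \to\ (-py/k,\,0)\ \to\ (0,\,\rho y),\qquad\quad (0,y)\ \to\ (p-py/k,\,k)\ \to\ (0,\,\rho y+(1-\rho)k).$$
If $|\rho|>1$, repeat the first move. If $\rho=-1$, alternate the two, so that $(0,y)$ goes to $(0,-y)$ and then to $(0,y+2k)$. Start at $\xi_0=(0,y_0)$, where $y_0$ has the sign of $k$ and is large enough in absolute value for Lemma~\ref{l:cheap} or its mirror image to apply at every step. We obtain points $\xi_0,\xi_1,\dots$ with $|\xi_j|\asymp r_j$. The first coordinate of $\xi_j$ is bounded for even $j$, and the second is bounded for odd $j$.

Take $K=|\xi_0|+1$. Then $\xi_j$ is $B_j$-cheap, where $B_0=1$ and $B_{j+1}=C\sqrt{r_j}\,(B_j+\sqrt{r_j})$. As $r_j$ grows at most exponentially, induction gives $B_j^2\le N_j:=C_1^{j+1}r_0\cdots r_{j-1}$ for a large constant $C_1$.

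Given $n$, choose $j$ with $N_j\le n\le N_{j+1}$. Then $\ell(n\xi_i,n)\le(K+1)n$ for $i=j-1$ and $i=j$. One of these two points is within $O(n)$ of some $b^{\pm N}$, and the other is within $O(n)$ of some $c^{\pm N'}$, where $N,N'\asymp nr_j$. Now apply \eqref{e:E}.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{t:path}}
In each case, the upper bound comes from Lemma~\ref{l:up} and the lower bound from Lemma~\ref{l:down}. The words $b^n$ and $c^n$ always give $\delta_\Phi(n)\succeq n^2$.

If $p\ne0=k$, then $t^na^{-n}t^{-n}a^n=b^{pn^2}$. It follows that
\begin{equation}\label{e:heis}
\|b^N\|\le C\sqrt{|N|}\qquad\text{for all }N.
\end{equation}

(1) By symmetry, assume that $q=0$. Then $R_c$ is bounded, by the mirror image of Lemma~\ref{l:rec}. If $p=0$ or $k\ne0$, then Lemma~\ref{l:rec} shows that $R_b$ is bounded too, so $\delta_\Phi(n)\simeq n^2$. If $p\neq0=k$, then $R_b(n)=O(n)$, and with \eqref{e:heis} we get $\delta_\Phi(n)\simeq n^3$.

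(2) By symmetry, assume that $k=0$. Then $R_b(n)=O(n)$ and \eqref{e:heis} holds. If $l=0$, then the same is true for $c$, and $\delta_\Phi(n)\simeq n^4$. If $l\ne0$, then the mirror image of Lemma~\ref{l:rec} gives
$$R_c(n)\ \le\ C+C\max_{m\le n}\min\{m,\,n/m\}\ =\ O(\sqrt n).$$
For the lower bound, conjugating $(0,y,n)$ by $d$ and then multiplying by $b^{-ln}$ produces $(0,y+qn,n)$. By \eqref{e:heis}, this takes $O(\sqrt n)$ extra letters. Starting from $t^{-n}$ and repeating $\lfloor\sqrt n\rfloor$ times shows that $\|c^{qn\lfloor\sqrt n\rfloor}\|=O(n)$. So $\delta_\Phi(n)\simeq n^2\cdot n^{3/2}=n^{7/2}$.

(3) If $-1<\rho\le1$, then Lemma~\ref{l:R} gives $\delta_\Phi(n)\simeq n^2$. Otherwise, Lemmas~\ref{l:R} and~\ref{l:E} give $\delta_\Phi(n)\simeq n^2E(n)^2$, which is the function in the statement. \qed

\end{document}
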